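\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PPAD}{\mathrm{PPAD}}

\title{Beyond Every Averaging Policy:\\
Near-Optimal Lower Bounds for Learning in Games via the Hardness of Sparse Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning dynamics compute a Coarse Correlated Equilibrium (CCE) by averaging some of their iterates. We determine how many iterates must be averaged when both the update rule and the averaging policy are arbitrary polynomial-time procedures with full knowledge of the game. In games with $n$ players and two actions each, Multiplicative Weights Update (MWU) and Carath\'eodory's theorem give an $\epsilon$-CCE that mixes $O(\min\{n,\epsilon^{-2}\})$ product distributions. We prove that this is optimal in the exponent. For every $\delta>0$, finding an $n^{-1/2}$-CCE that mixes at most $n^{1-\delta}$ product distributions is $\PPAD$-hard under randomized reductions when payoffs are given by a circuit. Unconditionally, it requires $2^{n^{\Omega(1)}}$ payoff queries. For smooth concave games with $O(\log(1/\epsilon))$ players, we prove that finding an $\epsilon$-CCE supported on $\epsilon^{-1+\delta}$ profiles is $\PPAD$-hard in the same sense. Hence the $O(1/T)$ rate of clairvoyant updates is the best polynomial rate that any efficient method can have in these games. Previous hardness results for normal-form and extensive-form games reached only subpolynomially many components.
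\end{abstract}

\section{Introduction}

Online learning is the standard way to reach a \textit{Coarse Correlated Equilibrium} (CCE) of a large game. The players generate a sequence of mixed strategy profiles, and the equilibrium is a mixture of the corresponding product distributions. With MWU, the uniform mixture of $T$ iterates has error $O(1/\sqrt T)$ \cite{CBL06}. Optimistic updates improve the dependence on $T$ at the price of a polynomial dependence on the number $n$ of players \cite{SALS15,DFG21}.

Piliouras, Sim and Skoulakis \cite{PSS22} pointed out that in self-play the \textit{averaging policy} is also a design choice. Their Clairvoyant MWU dynamics keep one iterate in every $\log T$, and the average of the kept iterates has error inversely proportional to their number. They asked what other averaging policies can achieve. Since then, the rate $O(1/T)$ has been obtained for the uniform average as well \cite{LFO26,ALM26}, and the current best regret bound is $O(\sqrt n\log m)$ for $m$ actions \cite{SP26,HL26}. In zero-sum matrix games, more elaborate procedures need only $\tilde O(\epsilon^{-2/3})$ rounds of payoff feedback \cite{KOS26}.

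To find where such improvements must end, we consider the following permissive protocol.
\begin{enumerate}
\item A central algorithm receives the complete description of the game.
\item It performs any polynomial-time computation, such as any polynomial number of rounds of self-play.
\item It outputs $T$ strategy profiles and arbitrary weights with which to average them.
\end{enumerate}
Every efficient update rule, combined with every efficient averaging policy, is a special case. We ask how small the error can be as a function of $T$.

\medskip
\noindent\textbf{Self-Play and Sparse Equilibria}

A CCE that mixes $T$ product distributions is called \textit{$T$-sparse}. A Nash equilibrium is $1$-sparse, so any obstacle to sparsity is computational. Foster, Golowich and Kakade \cite{FGK23} proved that every polynomial sparsity is hard to achieve in Markov games, where players have exponentially many policies. Much less is known for games in which no-regret learning is efficient. For extensive-form games of size $S$, the lower bound $2^{\log^{1/2-o(1)}S}$ of \cite{AKSZ24} was raised to $2^{\log^{1-o(1)}S}$ in \cite{PR24}.

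For normal-form games, the case $T=2$ was open until the recent work of Chen, Daskalakis, Farina, Golowich and Platanos \cite{CDFGP26}, which is the closest to ours. They prove $\PPAD$-hardness for every constant $T$ in three-player games. Assuming that $\PPAD$ has no quasipolynomial algorithms, they reach $T=\exp(\log^a S)$ at accuracy $\epsilon=\exp(-\log^b S)$, for all $0<a<b<1$. This bound is subpolynomial in both $S$ and $1/\epsilon$, so it excludes no polynomial rate of convergence.

\medskip
\noindent\textbf{Our Contribution and Results}

We prove polynomial lower bounds on sparsity whose exponents match the known algorithms.
\begin{itemize}
\item In $n$-player games with two actions per player, finding an $n^{1-\delta}$-sparse $n^{-1/2}$-CCE is $\PPAD$-hard under randomized reductions, for every $\delta>0$ (Theorem~\ref{t:main}). For every inverse-polynomial $\epsilon$, the threshold between tractable and intractable sparsity is therefore $\min\{n,\epsilon^{-2}\}$, up to an arbitrarily small change in the exponent (Corollary~\ref{c:threshold}).
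\item The same task requires $2^{n^{\Omega(1)}}$ payoff queries, without any complexity assumption.
\item Unless $\PPAD$ is tractable, an efficient method with error $O(n^a/T^b)$ must have $a\ge b-1/2$ (Corollary~\ref{c:rates}). Both MWU and the dynamics of \cite{SP26,HL26} meet this bound with equality.
\item In smooth concave games with $O(\log(1/\epsilon))$ players, finding an $\epsilon$-CCE supported on $\epsilon^{-1+\delta}$ profiles is hard in the same sense (Theorem~\ref{t:concave}). Clairvoyant updates use $O(1/\epsilon)$ profiles \cite{PSS22,FKLL22}.
\end{itemize}
Table~\ref{table:results} compares these bounds with earlier ones.

\renewcommand{\arraystretch}{1.25}
\begin{table}[t]
\centering\small
\caption{Sparsity of efficiently computable $\epsilon$-CCE. Here $S$ is the size of the game, $n$ is the number of players, and $D$ is the total dimension. Entries marked $\dagger$ assume that $\PPAD$ has no quasipolynomial algorithms.}
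\label{table:results}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Game Type}&\textbf{Tractable}&\textbf{Hard}&\textbf{Lower Bound}\\\midrule
Extensive form&$\mathrm{poly}(S,1/\epsilon)$&$2^{\log^{1-o(1)}S}$ $^\dagger$&\cite{PR24}\\
Three players, explicit&$O(\epsilon^{-1}\log S)$&every constant&\cite{CDFGP26}\\
Three players, explicit&$O(\epsilon^{-1}\log S)$&$\exp(\log^aS)$, $a<1$ $^\dagger$&\cite{CDFGP26}\\\midrule
Two actions, circuit&$O(\min\{n,\epsilon^{-2}\})$&$\min\{n,\epsilon^{-2}\}^{1-\delta}$&Corollary~\ref{c:threshold}\\
Smooth concave&$O(\min\{D,\epsilon^{-1}\})$&$D^{1-\delta}$ and $\epsilon^{-1+\delta}$&Theorem~\ref{t:concave}\\\bottomrule
\end{tabular}
\end{table}

\begin{remark}
Our finite games have many players and are described by circuits, while those of \cite{CDFGP26} have three players and explicit payoff tables. Neither result implies the other. We do not obtain a polynomial lower bound for a constant number of players.
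\end{remark}

\begin{remark}
Oracle lower bounds for first-order methods, such as \cite{OX21}, limit what can be learned about an unknown game in $T$ rounds. Their instances are zero-sum, so a single-profile equilibrium is easy to compute once the game is known. Our bounds hold after any polynomial amount of training.
\end{remark}

\noindent\textbf{The Philosophy and Design of the Hard Game}

We start from the method of \cite{FGK23,AKSZ24,PR24,CDFGP26}. A hard fixed-point problem is posed repeatedly, and a challenger, modeled on the kibitzer of \cite{BCIKMP10}, profits from wrong answers. A deviating player observes the earlier repetitions. Each repetition either lets her predict the next answer or reveals information about which component of the mixture is being played, and the second alternative can occur only $O(\log T)$ times. However, each observation must name one of the $M$ coordinates of the problem. The tree of histories thus has size $M^{\Theta(\log T)}$, which is polynomial only for constant $T$. We reduce the size to nearly $T$ in three steps.

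First, we keep only a random sample of the possible sequences of observed coordinates, which we call \textit{tracks}. If each track had its own answer, the algorithm could hide all variation in the coordinates that the track does not inspect. We therefore make all tracks inspect one common answer, the average of their proposals. Then $H$ repetitions cost only $2^{O(H)}\mathrm{poly}(M)$.

Second, we chain a constant number of short stages. Each stage passes on an \textit{address}, which is a rounding of its answers. The rounding has few possible outcomes in every small neighborhood. As a result, a $T$-sparse mixture visits few more than $T$ of the exponentially many addresses, even though the players randomize.

Third, we store the proposals for all addresses in the same variables, using random signs. Slightly more than $T$ players can then write arbitrary values at all the visited addresses, and each has a stake of about $1/\sqrt T$ in doing so. This makes the number of players and the accuracy nearly optimal at the same time.

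\section{Preliminaries \& Model}

\subsection{Normal Form Games and Concave Games}

A \textit{binary game} has $n$ players. Player $e$ chooses $a_e\in\{-1,1\}$ and receives $u_e(a)\in[0,1]$. The payoffs are given by a Boolean circuit, as in \cite{SV06}, or by an oracle for pure profiles when we count queries. We identify a mixed profile with its mean $x\in[-1,1]^n$, and write $\mu_x$ for the associated product distribution.

\begin{definition}
A distribution $\mu$ over profiles is an \textit{$\epsilon$-CCE} if $\E_{a\sim\mu}[u_e(a'_e,a_{-e})-u_e(a)]\le\epsilon$ for every player $e$ and every action $a'_e$. It is \textit{$T$-sparse} if it is presented as $\mu=\sum_{t=1}^T\lambda_t\mu_{x^t}$ for an arbitrary probability vector $\lambda$.
\end{definition}

In a \textit{concave game}, player $j$ chooses $x_j$ from a compact convex set $\mathcal X_j$, and her utility $U_j(x)$ is concave and differentiable in $x_j$. For concreteness, the sets $\mathcal X_j$ are boxes. The game is \textit{smooth} if $\mathcal X=\prod_j\mathcal X_j\subset\mathbb R^D$ lies in the Euclidean unit ball and the field $F(x)=(\nabla_{x_j}U_j(x))_j$ satisfies
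\[\norm{F(x)}_2\le1,\qquad \norm{F(x)-F(x')}_2\le\norm{x-x'}_2 .\]
The input is a program that evaluates the utilities and $F$ to any inverse-polynomial accuracy in polynomial time. An $\epsilon$-CCE is defined as above, and here its sparsity is the number of profiles in its support.

\subsection{Sparse Equilibria from Online Learning Dynamics}

The following upper bounds are known. We include their short proofs in Appendix~\ref{app}.

\begin{theorem}[Folklore; \cite{CBL06,PSS22,FKLL22}]\label{t:upper}
In randomized time polynomial in the input size and $1/\epsilon$, one can find an $\epsilon$-CCE of sparsity $\min\{2n+1,\lceil2/\epsilon^2\rceil\}$ in a binary game, and of sparsity $\min\{2D+1,\lceil8/\epsilon\rceil\}$ in a smooth concave game.
\end{theorem}

\subsection{Hard Fixed Points}

On $\mathbb R^M$ we use the normalized inner product $\langle z,z'\rangle=\frac1M\sum_kz_kz'_k$ and its norm $|z|$. The norms $\norm{\cdot}_1,\norm{\cdot}_2,\norm{\cdot}_\infty$ are the usual ones. The map $\clip$ truncates each coordinate to $[-1,1]$, and $\Ent$ denotes Shannon entropy in nats. We use one hardness result, with its domain rescaled to $[-1,1]^M$.

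\begin{theorem}[Rubinstein \cite{Rub16}, building on \cite{HPV89}; see also \cite{BR17}]\label{t:brouwer}
There are absolute constants $L\ge1$ and $\gamma\in(0,1)$ for which the following problem is $\PPAD$-hard. The input is a map $g:[-1,1]^M\to[-1,1]^M$ that satisfies $|g(z)-g(z')|\le L|z-z'|$ and can be evaluated to any inverse-polynomial accuracy in polynomial time. The task is to find $z$ with $|g(z)-z|\le2\gamma$. If $g$ is given by an oracle, every randomized algorithm with success probability $2/3$ needs $2^{\Omega(M)}$ queries.
\end{theorem}

Fix such a map and put $f(z)=g(z)-z$. We call $z$ a \textit{solution} if $|f(z)|\le\gamma$. Given a list that contains a solution, approximate evaluation of $g$ suffices to select a point with $|f(z)|\le2\gamma$. A problem is \textit{$\PPAD$-hard under randomized reductions} if a randomized polynomial-time algorithm for it gives one for every problem in $\PPAD$.

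\section{The Lookup Game}\label{s:game}

In this section we build a concave game from $g$. Both of our hardness results are derived from it.

Fix an even constant $B$, the number of \textit{stages}. We assume throughout that $M$ is sufficiently large in terms of $B$, since instances of bounded dimension can be solved by grid search. Set
\begin{equation}\label{e:param}
\begin{gathered}
K=\lceil32(L+1)/\gamma^2\rceil,\qquad H=\lceil K^2(B+2)\ln M\rceil,\qquad d=MH,\qquad R=4^HM^2,\\
T=M^{B^2},\qquad s=TM^{2B},\qquad N=s\,4^HM^8,\qquad \beta=32\sqrt s/N .
\end{gathered}
\end{equation}
The constants hidden in an exponent $O(B)$ are absolute. Thus $2^H$, $R$ and $N/T$ are all at most $M^{O(B)}$. We will also use
\begin{equation}\label{e:budget}
T(d+1)^B\le s\qquad\text{and}\qquad \ln s\le BH/K^2 .
\end{equation}

\subsection{Tracks, Rounding and Storage}

The game has three ingredients. Lemmas~\ref{l:tracks}, \ref{l:round} and \ref{l:store} are proved in Appendix~\ref{app}.

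\medskip\noindent\textbf{Tracks.} A \textit{trajectory} is a sequence $z=(z_1,\dots,z_H)\in[-1,1]^d$ with $z_h\in[-1,1]^M$. For each track $r\in[R]$ and level $h\in[H]$, the reduction draws a coordinate $\kappa_{r,h}\in[M]$ uniformly and independently. Track $r$ observes independent signs $\sigma_1,\dots,\sigma_H$, where $\sigma_h$ has mean $z_{h,\kappa_{r,h}}$. A prefix $\sigma\in\{-1,1\}^{h-1}$ therefore has probability
\[w_{r,\sigma}(z)=\prod_{l<h}\frac{1+\sigma_lz_{l,\kappa_{r,l}}}2 .\]
The next lemma says that these observations predict every random trajectory of low entropy, including one whose law is chosen with knowledge of the tracks.

\begin{lemma}\label{l:tracks}
With probability $1-o(1)$ the tracks have the following property. Let $(Z,q)\in[-1,1]^d\times\mathbb Z^d$ be any finitely supported random pair with $\norm{Z-q/K}_\infty\le1/K$. Let $r\in[R]$ be uniform and independent of $(Z,q)$. Given $(Z,q,r)$, let $\sigma$ be the signs that track $r$ observes on $Z$. Then
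\[\frac1H\sum_{h=1}^H\E\big|Z_h-\E[Z_h\mid r,\sigma_{<h}]\big|^2\le\frac2{K^2}+\frac{2\Ent(q)}H .\]
\end{lemma}

\noindent\textbf{Rounding.} For a trajectory $z$, let $\pi_z$ be the law of $\lfloor Kz+\theta\mathbf 1\rfloor$, where the scalar $\theta$ is uniform in $[0,1)$. Let $\rho_z$ be the probability distribution proportional to $\max\{\pi_z(q)-\frac1{2(d+1)},0\}$. The weights $\pi_z$ are the barycentric coordinates of $Kz$ in Kuhn's triangulation \cite{Kuhn60}. Roundings with $d+1$ local outcomes are also used in list-replicable learning \cite{DPVV23}.

\begin{lemma}\label{l:round}
For all trajectories $z,z'$:
\begin{enumerate}
\item $\pi_z$ is supported on at most $d+1$ points $q$, and each satisfies $\norm{z-q/K}_\infty\le1/K$;
\item $\norm{\rho_z-\rho_{z'}}_1\le8Kd\,\norm{z-z'}_\infty$;
\item if $\norm{z-z'}_\infty\le M^{-3}$, then $\supp\rho_{z'}\subseteq\supp\pi_z$.
\end{enumerate}
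\end{lemma}

\noindent\textbf{Storage.} An \textit{address} of stage $b\in[B+1]$ is a sequence $\alpha=(q_1,\dots,q_{b-1})$ of points of $\{-K,\dots,K\}^d$. We encode all addresses injectively as strings of $M^2$ bits. The reduction draws independent functions $\chi_1,\dots,\chi_N$ from these strings to $\{-1,1\}$, each with uniform and $4$-wise independent values. One output bit of a random polynomial of degree at most three over $\mathrm{GF}(2^{M^2})$ is such a function, and it can be evaluated in polynomial time.

\begin{lemma}\label{l:store}
With probability $1-o(1)$ the following holds. For every set $A$ of at most $s$ addresses and every $t\in[-1,1]^A$, there is $y\in[-1,1]^N$ with $\beta\sum_i\chi_i(\alpha)y_i=t_\alpha$ for all $\alpha\in A$.
\end{lemma}

From now on we fix tracks and signs that satisfy Lemmas~\ref{l:tracks} and~\ref{l:store}. They do not depend on $g$.

\subsection{Players and Utilities}

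For each stage $b\in[B]$ and level $h\in[H]$ there are two players, a \textit{proposer} and a \textit{challenger}. Let $J_h=[R]\times\{-1,1\}^{h-1}\times[M]$. Each of these two players chooses a point of $[-1,1]^{[N]\times J_h}$. The total dimension is
\begin{equation}\label{e:n}
n=2BNRM(2^H-1)\le M^{B^2+O(B)} .
\end{equation}

Fix a profile $x\in[-1,1]^n$ and an address $\alpha$ of stage $b$. The \textit{table} of a player $j$ at position $(b,h)$ is the vector $t\in\mathbb R^{J_h}$ given by
\begin{equation}\label{e:table}
t_{r,\sigma,k}=\beta\sum_{i=1}^N\chi_i(\alpha)\,x_{j,(i,r,\sigma,k)} .
\end{equation}
Write $t^{h,\mathrm P}$ and $t^{h,\mathrm C}$ for the tables of the proposer and the challenger. For $h=1,\dots,H$ in turn, define the \textit{answer} $z_h$ and the \textit{challenge} $p_h$ in $[-1,1]^M$ by
\begin{equation}\label{e:answer}
z_{h,k}=\frac1R\sum_{r,\sigma}w_{r,\sigma}(z)\clip\big(t^{h,\mathrm P}_{r,\sigma,k}\big),\qquad
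p_{h,k}=\frac1R\sum_{r,\sigma}w_{r,\sigma}(z)\clip\big(t^{h,\mathrm C}_{r,\sigma,k}\big).
\end{equation}
Here $\sigma$ ranges over $\{-1,1\}^{h-1}$, so the weights involve only $z_1,\dots,z_{h-1}$. We write $z(x,\alpha)$ for the resulting trajectory. The \textit{address process} of $x$ starts at the empty address $\alpha_1$ and continues by
\[\alpha_{b+1}=(\alpha_b,q_b),\qquad q_b\sim\rho_{z(x,\alpha_b)} .\]

To discourage table entries outside $[-1,1]$, put $\omega(t)=\max\{|t|-1,0\}$ for $t\in\mathbb R$ and
\[\varphi(t)=\begin{cases}K\omega(t)^2&\text{if }\omega(t)\le1/K,\\2\omega(t)-1/K&\text{otherwise.}\end{cases}\]
The function $\varphi$ is convex and vanishes on $[-1,1]$. Its derivative is bounded by $2$ and is $2K$-Lipschitz. Since $\varphi\ge2\omega-1/K$, we have
\begin{equation}\label{e:penalty}
ct-\varphi(t)\le c\,\clip(t)+1/K\qquad\text{for all }t\in\mathbb R,\ c\in[-2,2].
\end{equation}

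\begin{definition}[Lookup game]
Let $j$ be a player at position $(b,h)$ and let $t$ be her table. Let $c=p_h$ if she is the proposer and $c=f(z_h)$ if she is the challenger. Her utility is
\begin{equation}\label{e:utility}
U_j(x)=\E_{\alpha_b}\Big[\frac1{RM}\sum_{(r,\sigma,k)\in J_h}w_{r,\sigma}(z)\big(c_k\,t_{r,\sigma,k}-\varphi(t_{r,\sigma,k})\big)\Big],
\end{equation}
where $z$, $c$ and $t$ are evaluated at $(x,\alpha_b)$.
\end{definition}

In \eqref{e:utility}, \textit{only the table $t$ depends on player $j$'s own strategy}. Indeed, the law of $\alpha_b$ is determined by earlier stages, the weights are determined by earlier levels, and $c$ is determined by earlier levels and the other player at $(b,h)$. Hence $U_j$ is concave in $x_j$. For a coordinate $e=(j,(i,r,\sigma,k))$,
\begin{equation}\label{e:G}
\frac{\partial U_j}{\partial x_e}=\frac{4\beta}{RM}\,G_e(x),\qquad
G_e(x):=\frac14\E_{\alpha_b}\Big[\chi_i(\alpha_b)\,w_{r,\sigma}(z)\big(c_k-\varphi'(t_{r,\sigma,k})\big)\Big]\in[-1,1].
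\end{equation}

A profile reaches at most $(d+1)^B$ addresses in each stage. The bit length of the numbers in \eqref{e:answer} grows by at most a constant factor per level, and $2^H$ is polynomial in $M$. Thus $U_j$ and $G_e$ can be computed in polynomial time from polynomially many values of $g$. These values enter only through $c$, so approximating them is enough.

\begin{lemma}\label{l:stable}
Suppose that the proposers' tables of two profiles at an address differ by at most $\tau$ in every entry. Then their trajectories satisfy $\norm{z_h-z'_h}_\infty\le2^{h-1}\tau$ and $\sum_{\sigma\in\{-1,1\}^{h-1}}|w_{r,\sigma}(z)-w_{r,\sigma}(z')|\le(2^{h-1}-1)\tau$ for all $h$ and $r$. If the challengers' tables also differ by at most $\tau$, then $\norm{p_h-p'_h}_\infty\le2^{h-1}\tau$.
\end{lemma}
\begin{proof}
The $\ell_1$ distance between two product measures is at most the sum of the distances between their factors. So the weights differ by at most $\sum_{l<h}\norm{z_l-z'_l}_\infty$ in $\ell_1$. By \eqref{e:answer}, $\norm{z_h-z_h'}_\infty\le\tau+\sum_{l<h}\norm{z_l-z'_l}_\infty$, and likewise for $p_h$. The claims follow by induction on $h$.
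\end{proof}

\subsection{Profitable Deviations via Low Entropy}

We now prove the main property of the game: a distribution that visits few addresses either exposes a solution or leaves the players with large regret.

\begin{theorem}\label{t:core}
Let $x$ be a finitely supported random profile, and run the address process of $x$. Suppose that $\alpha_{B+1}$ takes at most $s$ values in total. Then at least one of the following holds.
\begin{enumerate}
\item For uniformly random $(b,h)$, the answer $z_h(x,\alpha_b)$ is a solution with probability more than $1/2$.
\item There is a fixed profile $y\in[-1,1]^n$ with $\sum_j\E\big[U_j(y_j,x_{-j})-U_j(x)\big]\ge BH\gamma^2/8$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a stage $b$ and write $z=z(x,\alpha_b)$. Draw an independent uniform track $r$, and let $\sigma$ be the signs that it observes on $z$, using fresh randomness. Define the prediction
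\[\bar z_h=\bar z_h(\alpha_b,r,\sigma_{<h}):=\E[z_h\mid\alpha_b,r,\sigma_{<h}]\in[-1,1]^M,\]
and set it to zero on arguments of probability zero. Conditionally on each value of $\alpha_b$, Lemma~\ref{l:tracks} applies to the pair $(z,q_b)$. Hence
\[\frac1H\sum_h\E|z_h-\bar z_h|^2\le\frac2{K^2}+\frac{2\Ent(q_b\mid\alpha_b)}H .\]
By the chain rule, $\sum_b\Ent(q_b\mid\alpha_b)=\Ent(\alpha_{B+1})\le\ln s$. Averaging over $b$ and using \eqref{e:budget} bounds the mean squared prediction error by $4/K^2$. By Cauchy--Schwarz,
\begin{equation}\label{e:predict}
\frac1{BH}\sum_{b,h}\E|z_h-\bar z_h|\le\frac2K .
\end{equation}

Next we choose the deviations at position $(b,h)$. The address $\alpha_b$ is a prefix of $\alpha_{B+1}$, so it takes at most $s$ values. Apply Lemma~\ref{l:store} separately for each $(r,\sigma,k)\in J_h$. This gives strategies whose tables, at every possible value $\alpha$ of $\alpha_b$, are
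\[t^{h,\mathrm P}_{r,\sigma,k}=g\big(\bar z_h(\alpha,r,\sigma)\big)_k,\qquad t^{h,\mathrm C}_{r,\sigma,k}=\tfrac12f\big(\bar z_h(\alpha,r,\sigma)\big)_k .\]
These entries lie in $[-1,1]$ and incur no penalty. A unilateral deviation changes only the deviator's table in \eqref{e:utility}. The expected utilities of the two deviations are therefore
\[\E\langle p_h,g(\bar z_h)\rangle\qquad\text{and}\qquad\tfrac12\E\langle f(z_h),f(\bar z_h)\rangle .\]
On the other hand, by \eqref{e:penalty} and \eqref{e:answer}, the expected utilities of the two players under $x$ sum to at most
\[\E\langle p_h,z_h\rangle+\E\langle f(z_h),p_h\rangle+\frac2K=\E\langle p_h,g(z_h)\rangle+\frac2K .\]
Recall that $|p_h|\le1$ and $|f|\le2$, and that $f$ is $(L+1)$-Lipschitz. The two players together gain at least
\begin{align*}
&\tfrac12\E\langle f(z_h),f(\bar z_h)\rangle+\E\langle p_h,g(\bar z_h)-g(z_h)\rangle-\frac2K\\
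&\qquad\ge\tfrac12\E|f(z_h)|^2-(2L+1)\,\E|z_h-\bar z_h|-\frac2K .
\end{align*}
If the first alternative fails, the average of $\E|f(z_h)|^2$ over $(b,h)$ is at least $\gamma^2/2$. By \eqref{e:predict}, the average gain per position is then at least $\gamma^2/4-(4L+4)/K\ge\gamma^2/8$.
\end{proof}

\section{Hardness of Sparse Coarse Correlated Equilibria}

We now turn each coordinate of the lookup game into a player with two actions. A product distribution can have exponentially many pure profiles in its support, so we must show that it still visits few addresses.

\begin{theorem}\label{t:main}
For every $\delta\in(0,1)$, finding an $n^{-1/2}$-CCE of sparsity at most $n^{1-\delta}$ in an $n$-player binary game is $\PPAD$-hard under randomized reductions. Moreover, there is $c>0$, depending only on $\delta$, such that every randomized algorithm that solves this problem with probability $2/3$ needs at least $2^{n^c}$ payoff queries, for infinitely many $n$.
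\end{theorem}

\begin{proof}
By \eqref{e:n}, we can choose the constant $B$ so that $n^{1-\delta}\le T$. For $a\in\{-1,1\}^n$, let $a^{e\to0}$ be $a$ with coordinate $e$ replaced by $0$. Define
\[u_e(a)=\frac{1+a_e\,G_e(a^{e\to0})}2\in[0,1].\]
The reduction outputs a circuit that computes these payoffs to within $1/n$. Let $\mu=\sum_{t=1}^T\lambda_t\mu_{x^t}$ be an $n^{-1/2}$-CCE of the circuit game. It is a $3n^{-1/2}$-CCE for the exact payoffs, so
\[\E_{a\sim\mu}\big[(y_e-a_e)\,G_e(a^{e\to0})\big]\le6n^{-1/2}\qquad\text{for all $e$ and all }y_e\in[-1,1].\]
In \eqref{e:G}, the coordinate $x_e$ affects $G_e$ only through the argument of $\varphi'$, where its coefficient is $\pm\beta$. Hence $|G_e(a)-G_e(a^{e\to0})|\le K\beta/2$, and
\begin{equation}\label{e:cce}
\frac1n\sum_e\E_{a\sim\mu}\big[(y_e-a_e)\,G_e(a)\big]\le6n^{-1/2}+K\beta\qquad\text{for all }y\in[-1,1]^n .
\end{equation}

We next bound the number of addresses. For each component $t$, let $A^t_1$ contain only the empty address, and let
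\[A^t_{b+1}=\big\{(\alpha,q):\alpha\in A^t_b,\ q\in\supp\pi_{z(x^t,\alpha)}\big\}.\]
These sets depend only on the mean $x^t$, and $|A^t_{B+1}|\le(d+1)^B$. Put $\tau=2^{-H}M^{-3}$. Draw $t\sim\lambda$ and then $a\sim\mu_{x^t}$. Let $\mathcal E$ be the event that, at every address in $A^t_1\cup\dots\cup A^t_B$, every table entry of $a$ is within $\tau$ of the same entry of $x^t$.

Given $t$, each entry \eqref{e:table} of $a$ is a sum of $N$ independent terms in $[-\beta,\beta]$, and its mean is the corresponding entry of $x^t$. By Hoeffding's inequality, it deviates by more than $\tau$ with probability at most
\[2\exp\Big(-\frac{\tau^2}{2N\beta^2}\Big)=2\exp\Big(-\frac{M^2}{2048}\Big).\]
There are polynomially many entries, so $\Pr[\mathcal E]\ge1-e^{-M}$.

On $\mathcal E$, Lemma~\ref{l:stable} gives $\norm{z(a,\alpha)-z(x^t,\alpha)}_\infty\le M^{-3}$ for every $\alpha\in A^t_b$ with $b\le B$. By Lemma~\ref{l:round}(3) and induction on $b$, the address process of $a$ stays in the sets $A^t_b$. Conditionally on $\mathcal E$, the final address therefore takes at most $T(d+1)^B\le s$ values. We apply Theorem~\ref{t:core} to the law of $a$ given $\mathcal E$.

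Suppose that its second alternative holds, with profile $y$. By concavity, \eqref{e:G} and \eqref{e:n},
\[\frac1n\sum_e\E\big[(y_e-a_e)\,G_e(a)\mid\mathcal E\big]\ge\frac1n\cdot\frac{RM}{4\beta}\cdot\frac{BH\gamma^2}8\ge\frac{\gamma^2}{2048\cdot2^H\sqrt s}=:\Delta .\]
Outside $\mathcal E$ each summand is at least $-2$. Since $\Delta$ is inverse polynomial in $M$, the left side of \eqref{e:cce} is at least $(1-e^{-M})\Delta-2e^{-M}\ge\Delta/2$. But
\[n^{-1/2}\le N^{-1/2}=\frac1{2^H\sqrt s\,M^4}\qquad\text{and}\qquad K\beta=\frac{32K}{4^H\sqrt s\,M^8}\]
are both $o(\Delta)$. This contradicts \eqref{e:cce}.

Hence the first alternative holds. Sample $a\sim\mu$ and list the answers at all addresses that $a$ reaches. With probability at least $1/3$, this list contains a solution. Repeating the procedure and checking the candidates solves the problem of Theorem~\ref{t:brouwer} in randomized polynomial time.

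Finally, the reduction uses $g$ only as an oracle. Each payoff query, and the final decoding, takes $\mathrm{poly}(M)$ queries to $g$. So $2^{\Omega(M)}$ payoff queries are necessary, and $M\ge n^{\Omega(1/B^2)}$ by \eqref{e:n}.
\end{proof}

The proof uses the equilibrium conditions only through \eqref{e:cce}. Thus the theorem holds even if only the \textit{average} of the players' regrets is required to be small. It also applies to correlated equilibria, since they are CCE. Together with Theorem~\ref{t:upper}, it locates the threshold at every inverse-polynomial accuracy.

\begin{corollary}\label{c:threshold}
Fix $a>0$ and $\delta\in(0,1)$, and let $\epsilon=n^{-a}$. Finding an $\epsilon$-CCE of sparsity at most $\min\{n,\epsilon^{-2}\}^{1-\delta}$ in an $n$-player binary game is $\PPAD$-hard under randomized reductions.
\end{corollary}
\begin{proof}
For $a\ge1/2$ this follows directly from Theorem~\ref{t:main}. For $a<1/2$, take an $n_0$-player game from that theorem with parameter $\delta/2$. Add players who have constant payoffs and affect nobody, until $n=\lceil n_0^{1/(2a)}\rceil$. Then $n_0\le\epsilon^{-2}\le2n_0$, and $(2n_0)^{1-\delta}\le n_0^{1-\delta/2}$ for large $n_0$. Removing the added players from a CCE preserves its accuracy and its sparsity.
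\end{proof}

\begin{corollary}\label{c:rates}
Suppose that a randomized algorithm, given a binary game and $T$, runs in time polynomial in the input size and $T$, and outputs a $T$-sparse $O(n^a/T^b)$-CCE, where $a\ge0$ and $b>0$ are constants. Then $a\ge b-1/2$, unless every problem in $\PPAD$ has a randomized polynomial-time algorithm.
\end{corollary}
\begin{proof}
If $a<b-1/2$, choose $\delta$ with $a-b(1-\delta)<-1/2$. For $T=\lfloor n^{1-\delta}\rfloor$ the error is $o(n^{-1/2})$, and Theorem~\ref{t:main} applies.
\end{proof}

For $a=0$, the corollary says that the exponent $1/2$ of MWU is the best possible without a polynomial dependence on $n$. For $b=1$, it says that efficient learners cannot replace the factor $\sqrt n$ in the regret bounds of \cite{SP26,HL26} by a smaller power of $n$, even if they know the game and coordinate.

\subsection{Optimality of the Clairvoyant Rate in Smooth Games}

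\begin{theorem}\label{t:concave}
For every $\delta\in(0,1)$, the following problem is $\PPAD$-hard under randomized reductions. Given $1/\epsilon$ in unary and a smooth concave game with $O(\log(1/\epsilon))$ players and total dimension $D\le1/\epsilon$, find an $\epsilon$-CCE supported on at most $\epsilon^{-1+\delta}$ profiles.
\end{theorem}

\begin{proof}
We first bound the Lipschitz constant of $G=(G_e)_e$. By Cauchy--Schwarz, the tables of two profiles $x,x'$ differ at every address by at most $\tau=\beta\sqrt N\norm{x-x'}_2$ per entry. By Lemmas~\ref{l:stable} and~\ref{l:round}(2), the quantities in \eqref{e:G} change as follows:
\begin{itemize}
\item the law of $\alpha_b$ by at most $8BKd\,2^H\tau$ in $\ell_1$;
\item the weight $w_{r,\sigma}$ by at most $2^H\tau$;
\item the coefficient $c_k$ by at most $(L\sqrt M+1)2^H\tau$;
\item the value of $\varphi'$ by at most $2K\tau$.
\end{itemize}
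Since $d=O(M\ln M)$, we get $|G_e(x)-G_e(x')|\le2^HM^2\tau$. Thus $G$ is $\Lambda$-Lipschitz in $\ell_2$, where
\[\Lambda=\big\lceil2^HM^2\beta\sqrt{Nn}\,\big\rceil\le\sqrt s\,M^{O(B)} .\]

Let $\ell=\lceil\sqrt n\rceil$. We rescale the lookup game to the cube $[-1/\ell,1/\ell]^n$, which lies in the unit ball, by setting
\[V_j(\xi)=\frac{RM}{4\beta\Lambda\ell^2}\,U_j(\ell\xi).\]
By \eqref{e:G}, the field of this game is $G(\ell\xi)/(\Lambda\ell)$. It has norm at most $1$ and is $1$-Lipschitz, so the game is smooth. Because $\beta\ell^2\le\sqrt s\,M^{O(B)}$, there is an absolute integer constant $C$ such that $\epsilon:=M^{-B^2-CB}$ satisfies
\[\epsilon<\frac{RM}{4\beta\Lambda\ell^2}\cdot\frac{\gamma^2}{16}\qquad\text{and}\qquad D=n\le1/\epsilon .\]
The number of players is $2BH=O(\log(1/\epsilon))$. Choosing $B\ge C/\delta$ gives $\epsilon^{-1+\delta}\le T$.

Consider an $\epsilon$-CCE supported on at most $T$ profiles. These profiles reach at most $T(d+1)^B\le s$ final addresses, so Theorem~\ref{t:core} applies. Under its second alternative, one of the $2BH$ players would gain at least $\gamma^2/16$ in $U_j$, and hence more than $\epsilon$ in $V_j$. So the first alternative holds, and we find a solution by listing all answers of all the profiles.
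\end{proof}

\section{Conclusion}

We have determined, up to an arbitrarily small change in the exponent, how many iterates an efficient algorithm must average to reach a CCE in two classes of games. The number is $\min\{n,\epsilon^{-2}\}$ in binary games, where it is attained by MWU followed by a reweighting of its iterates. It is $1/\epsilon$ in smooth concave games, where it is attained by clairvoyant updates. Unless $\PPAD$ is tractable, no other update rule or averaging policy improves these worst-case exponents, even with full knowledge of the game.

The main remaining question is whether polynomial sparsity is hard for explicit games with three players. Our utilities depend on the other players' variables through functions of high degree, so our construction does not settle it. It would also be interesting to find the correct dependence on the number of actions when $\epsilon\ll n^{-1/2}$, and to derandomize Lemmas~\ref{l:tracks} and~\ref{l:store}.

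\appendix
\section*{Appendix}
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{l:tracks}]
Let $\nu$ be the law of $Z$. For a track $\kappa\in[M]^H$ with signs $\sigma$, put
\[V^\nu_h(\kappa,k)=\E\big(Z_{h,k}-\E[Z_{h,k}\mid\sigma_{<h}]\big)^2\in[0,1].\]
The left side of the lemma is the average of $V^\nu_h(\kappa_r,k)$ over $r$, $h$ and $k$.

\smallskip\noindent\textit{The observed coordinates.} Fix $\kappa$. Let $m_h=\E[Z_{h,\kappa_h}\mid\sigma_{<h}]$ and $m'_h=\E[Z_{h,\kappa_h}\mid\sigma_{<h},q]$. These are also the corresponding conditional means of $\sigma_h$. By Pinsker's inequality and the chain rule for mutual information,
\[\sum_h\E(m'_h-m_h)^2\le2\sum_hI(q;\sigma_h\mid\sigma_{<h})\le2\Ent(q).\]
Moreover, $\E(Z_{h,\kappa_h}-m'_h)^2\le K^{-2}$, because $q/K$ predicts $Z$ to within $1/K$. The two errors are orthogonal, so
\begin{equation}\label{e:observed}
\frac1H\sum_hV^\nu_h(\kappa,\kappa_h)\le\frac1{K^2}+\frac{2\Ent(q)}H .
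\end{equation}

\noindent\textit{The other coordinates.} Define
\[\Gamma^\nu(\kappa)=\frac1H\sum_h\Big(\frac1M\sum_kV^\nu_h(\kappa,k)-V^\nu_h(\kappa,\kappa_h)\Big)\in[-1,1].\]
By \eqref{e:observed}, it suffices to show that, with probability $1-o(1)$, we have $\frac1R\sum_r\Gamma^\nu(\kappa_r)\le K^{-2}$ for all $\nu$ simultaneously. Since $V_h^\nu(\kappa,k)$ depends on $\kappa$ only through $\kappa_{<h}$, the variable $\Gamma^\nu(\kappa)$ has mean zero for uniform $\kappa$. For a fixed $\nu$, Hoeffding's inequality gives
\begin{equation}\label{e:fixed}
\Pr\Big[\frac1R\sum_r\Gamma^\nu(\kappa_r)>\frac1{2K^2}\Big]\le\exp\Big(-\frac R{8K^4}\Big).
\end{equation}

We cover all laws $\nu$ by Maurey's sampling argument. Write $w_{\kappa,\sigma}(z)$ for the probability of the prefix $\sigma$ on track $\kappa$. Then
\[V^\nu_h(\kappa,k)=\sum_{\sigma\in\{-1,1\}^{h-1}}\ \min_{m\in[-1,1]}\E_\nu\big[w_{\kappa,\sigma}(Z)(Z_{h,k}-m)^2\big].\]
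Consider the test functions $w_{\kappa,\sigma}(z)\,z_{h,k}^{\,i}$ for $i\in\{0,1,2\}$ and all $h$, $\kappa_{<h}$, $\sigma$ and $k$. There are at most $3(2M)^H$ of them. Each takes values in $[-1,1]$ and is $(H+2)$-Lipschitz in $\ell_\infty$. Put $\eta=2^{-H-3}K^{-2}$. If two laws agree to within $\eta$ on the expectation of every test function, then their values of $V_h$ differ by at most $2^{H+1}\eta$. Their values of $\Gamma$ therefore differ by at most $1/(2K^2)$, at every $\kappa$.

Let $Q=\lceil8\eta^{-2}\ln(12(2M)^H)\rceil$. By Hoeffding's inequality and a union bound, the empirical law of $Q$ samples from $\nu$ agrees with $\nu$ to within $\eta/2$ on all test functions with probability at least $1/2$. Rounding the samples to a grid of mesh at most $\eta/(2(H+2))$ adds an error of at most $\eta/2$. So every $\nu$ is approximated to within $\eta$ by the empirical law of $Q$ grid points. The logarithm of the number of such laws is
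\[O\big(Q\cdot MH\cdot\ln(H/\eta)\big)=O\big(4^HMH^3\ln M\big)=o(R),\]
because $H=O(\ln M)$ and $R=4^HM^2$. A union bound of \eqref{e:fixed} over these laws completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:round}]
As $\theta$ runs through $[0,1)$, each coordinate of $\lfloor Kz+\theta\mathbf 1\rfloor$ changes at most once and stays within $1$ of the corresponding coordinate of $Kz$. This proves (1). It also shows that the unnormalized weights defining $\rho_z$ have total mass at least $1/2$.

Use the same $\theta$ for $z$ and $z'$. A given coordinate is rounded differently with probability at most $K\norm{z-z'}_\infty$. So the total variation distance between $\pi_z$ and $\pi_{z'}$ is at most $Kd\norm{z-z'}_\infty$. The unnormalized weights therefore differ by at most $2Kd\norm{z-z'}_\infty$ in $\ell_1$. Normalizing nonnegative vectors of mass at least $1/2$ multiplies their distance by at most $4$, which proves (2).

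For (3), if $\rho_{z'}(q)>0$, then $\pi_z(q)>\frac1{2(d+1)}-KdM^{-3}$. This is positive for large $M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:store}]
We use the standard net argument from compressed sensing \cite{BDDW08}. Fix a set $A$ of $s$ strings and $v\in\mathbb R^A$ with $\norm v_2=1$. Put $S_i(v)=\sum_\alpha v_\alpha\chi_i(\alpha)$. By $4$-wise independence, $\E S_i^2=1$ and $\E S_i^4\le3$. The Paley--Zygmund inequality gives $\Pr[|S_i|\ge1/2]\ge3/16$. The variables $S_i$ are independent. So, except with probability $e^{-N/128}$, at least $N/8$ of them satisfy $|S_i|\ge1/2$, and then $\sum_i|S_i(v)|\ge N/16$.

There are at most $2^{M^2s}$ sets $A$. The unit sphere of $\mathbb R^A$ has a $\frac1{32\sqrt s}$-net of size at most $(1+64\sqrt s)^s$. Since $N\ge sM^8$, with probability $1-o(1)$ the last inequality holds for every $A$ and every net point. Passing from a unit vector to the nearest net point changes each $S_i$ by at most $1/32$. Thus, for every $A$ and every $v\in\mathbb R^A$,
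\[\beta\sum_i|S_i(v)|\ge\frac{\beta N}{32}\norm v_2=\sqrt s\,\norm v_2\ge\norm v_1 .\]
The left side is the support function of the compact convex set $\{(\beta\sum_i\chi_i(\alpha)y_i)_{\alpha\in A}:y\in[-1,1]^N\}$. The right side is the support function of $[-1,1]^A$. Hence the first set contains the second. Smaller sets $A$ are handled by enlarging them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
In a binary game, run MWU for $T=\lceil2/\epsilon^2\rceil$ rounds on payoff vectors estimated by sampling to within $\epsilon/4$. Each player's average regret for the estimated payoffs is at most $\sqrt{\ln2/(2T)}\le\epsilon/2$. The estimated regrets of a round, one for each player and action, form a vector in $\mathbb R^{2n}$. By Carath\'eodory's theorem, we can find weights on at most $2n+1$ rounds that give the same average. The true regrets exceed the estimated ones by at most $\epsilon/2$.

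In a smooth concave game, let $x^t$ be the fixed point of $x\mapsto\Pi_{\mathcal X}(x^{t-1}+F(x)/2)$, where $\Pi_{\mathcal X}$ is the Euclidean projection. This map is a contraction with constant $1/2$. For each player $j$ and each $y\in\mathcal X_j$, the projection inequality gives
\[F_j(x^t)\cdot(y-x^t_j)\le2(x^t_j-x^{t-1}_j)\cdot(y-x^t_j)\le\norm{y-x^{t-1}_j}_2^2-\norm{y-x^t_j}_2^2 .\]
By concavity and telescoping, the total regret is at most $4$. So $\lceil8/\epsilon\rceil$ iterates give an $(\epsilon/2)$-CCE. Computing each fixed point to within a small constant multiple of $\epsilon$ takes $O(\log(1/\epsilon))$ iterations and adds at most $\epsilon/4$ to the error. Finally, the left side above is a linear function of the vector $(F(x^t),(F_j(x^t)\cdot x^t_j)_j)$, which has at most $2D$ entries. Carath\'eodory's theorem, applied to sufficiently accurate estimates of these vectors, reduces the support to $2D+1$ profiles at a further cost of $\epsilon/4$.
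\end{proof}

\end{document}
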